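\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bK}{\mathbf K}
\newcommand{\bs}{\backslash}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}

\title{Residual automorphic forms and the rationality of the spectral
decomposition over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a global function field, automorphic forms are functions on a countable
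set, and automorphisms of $\C$ act on their values. This action visibly
preserves cuspidality. That it should preserve square-integrability is
suggested by Arthur's conjectures, and for $GL(n)$ it follows from the
classification of M\oe glin and Waldspurger. We prove it for every split
reductive group and every level. More generally, we show that the orthogonal
projections in Langlands' decomposition of $L^2$ have rational kernels, and that
the Satake parameters of all discrete representations consist of Weil numbers,
with only finitely many possible weights. The arithmetic input is the recent
Ramanujan--Arthur theorem for cusp forms.

\vspace{.2cm}
\noindent keywords: residual Eisenstein series, function fields, Weil numbers,
spectral decomposition, unitary representations, Arthur's conjectures.
\end{abstract}

\section{Introduction}\label{sec:intro}

The sequence $(\sqrt2-1)^n$ is square-summable, and its Galois conjugate is
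not. Far out in a cusp, an automorphic form over a function field is a sum of
such geometric progressions, possibly multiplied by polynomials. There is
therefore no formal reason why a conjugate of a square-integrable form should be
square-integrable. For $GL(2)$ no trouble occurs: the residual forms are
characters, and they come from the pole of a zeta function at the rational
number $q^{-s}=1/q$. For a general group the residual spectrum has not been
classified, and it could a priori involve zeros of $L$-functions and poles of
ramified intertwining operators.

Miller \cite{Miller} proved the unitarity of Arthur's spherical representations
of exceptional groups by realizing them as residues of Eisenstein series. He
reads off square-integrability from the exponents of the constant term, using a
criterion of Langlands, and unitarity at every place is then automatic. We apply
the same test to the conjugates of an arbitrary residual form. The form itself
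remains unknown, but its exponents can be controlled well enough for the
criterion to survive conjugation.

Let $F$ be a global function field with constant field $\mathbb F_q$ and adeles
$\A$. Let $G$ be a split connected reductive group over $F$, with split maximal
torus $T$, Weyl group $W$, and dual group $\widehat G$. All Levi subgroups $M$
will contain $T$. Write $A_M$ for the largest torus in the center of $M$, and
$\fa_M=X_*(A_M)\otimes\R$. Fix an idele $a$ with $|a|=q^{-1}$, and set
$\Xi_M=\{y(a)\mid y\in X_*(A_M)\}$. This is a cocompact lattice in
$A_M(F)\bs A_M(\A)$; in particular $\Xi_G$ is trivial when $G$ is semisimple.
Let $K=\prod K_v$ be an open subgroup of $\bK=\prod G(\mathcal O_v)$, and put
\[
  \cX\ =\ G(F)\bs G(\A)/K\,\Xi_G .
\]
We give $K$ volume one, so that each point of $\cX$ has rational measure. The
discrete spectrum $L^2_\disc(\cX)$ is the finite-dimensional space of
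square-integrable automorphic forms on $\cX$. For $\tau\in\Aut(\C)$ we write
$\tau f$ for the function $\tau\circ f$.

By a {\em Weil number} we mean a nonzero algebraic number whose conjugates all
have the same absolute value. Weil numbers form a group, which contains all
roots of its elements. An automorphic representation has {\em weight}
$\lambda\in\fa_T^*/W$ if, at each unramified place $v$, its Satake parameter has
a representative $c_v\in\widehat T$ such that
\begin{equation}\label{weight}
  y(c_v)\ \text{ is a Weil number of absolute value }\
  q_v^{-\langle\lambda,y\rangle}
  \qquad\text{for all } y\in X_*(T)=X^*(\widehat T).
\end{equation}
For a Levi subgroup $L$, let $L^2_{L,\lambda}$ be the closed span of the wave
packets of unitary Eisenstein series induced from those discrete representations
of $L(\A)/\Xi_L$ whose weight lies in the $W$-orbit $\lambda$.

\begin{thm}\label{main}
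Let $F$, $G$, and $K$ be as above.
\begin{enumerate}
\item[(a)] Every irreducible subrepresentation of $L^2(G(F)\bs G(\A)/\Xi_G)$ has
a weight. The weights lie in a finite set depending only on the root datum of
$G$.
\item[(b)] If $f\in L^2_\disc(\cX)$ and $\tau\in\Aut(\C)$, then
$\tau f\in L^2_\disc(\cX)$. The discrete spectrum and the residual spectrum each
have a basis of $\Q$-valued functions.
\item[(c)] The inner product of two $\Q$-valued functions in $L^2_\disc(\cX)$ is
rational. In the finite orthogonal decomposition
\[
  L^2(\cX)\ =\ \bigoplus_{L,\,\lambda}L^2_{L,\lambda}\,,
\]
where $L$ is taken up to conjugacy, the projection onto each summand has a
$\Q$-valued kernel on $\cX\times\cX$.
\end{enumerate}
\end{thm}

The proof rests on the following theorem about cusp forms. It is the part of the
main result of the preprint \cite{OpenAI} that we need, and we use it without
reproving it.

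\begin{thm}[\cite{OpenAI}]\label{cusp}
Let $\sigma$ be a cuspidal automorphic representation of a split semisimple
group over $F$. There is an $\mathfrak{sl}_2$-triple $(e,h,f)$ in the dual Lie
algebra such that, for almost all $v$ and all $\tau\in\Aut(\C)$, the hyperbolic
part of $\tau(c_v(\sigma))$ is conjugate to $q_v^{h/2}$.
\end{thm}

\noindent For part (b) this is needed only for the derived groups of proper Levi
subgroups. When these have type $A$, as for $G_2$ and $Sp(4)$, it is a theorem
of L.~Lafforgue \cite{LL}.

The closest earlier work is \cite{OpenAI} itself, which obtains a rational
decomposition of the {\em cuspidal} subspace. Beyond cusp forms, the conclusions
of (a) and (b) could be extracted from explicit descriptions of the residual
spectrum, such as those for $GL(n)$ \cite{MWGL} and for the everywhere
unramified Borel Eisenstein series \cite{KO}. Over number fields, the Galois
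stability of the cohomological discrete spectrum is approached topologically
\cite{Clozel,Nair}. Arthur's conjectures \cite{Arthur} predict more than (a),
namely that each weight has the form $h/2$. We do not prove this for residual
representations.

Gaitsgory, Lafforgue, and Raskin \cite{GLR} conjecturally compare an
$\ell$-adic filtration on unramified automorphic functions with one defined by
the analytic spectrum of Hecke operators. Such a comparison can hold for every
identification $\overline\Q_\ell\cong\C$ only if the analytic side is defined
over $\Q$. The second statement below gives this rationality at every level. The
first extends the mechanism of \cite{Miller} to Galois conjugates.

\begin{cor}\label{thecor}
\begin{enumerate}
\item[(i)] Let $\Pi$ be an irreducible subrepresentation of
$L^2(G(F)\bs G(\A)/\Xi_G)$. For every place $v$ and every $\tau\in\Aut(\C)$, the
conjugate $\tau\Pi_v$ is unitarizable. The field of rationality of $\Pi$ is a
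totally real or CM number field.
\item[(ii)] Suppose $K_v=G(\mathcal O_v)$, and let $\Lambda\subset\fa_T^*/W$.
Consider the finitely supported functions on $\cX$ whose spectral measure for
the Hecke algebra at $v$ is carried by Satake parameters with hyperbolic part in
$q_v^{-\Lambda}$. This space is defined over $\Q$.
\end{enumerate}
\end{cor}

\begin{proof}
By theorem~\ref{main}(b), $\tau\Pi$ occurs in the discrete spectrum, at the same
level as $\Pi$. Hence its local components are unitary, and $\Pi$ has finitely
many conjugates. Unitarity also gives
$\overline{\tau\Pi}\cong(\tau\Pi)^\vee\cong\tau(\Pi^\vee)\cong\tau\overline\Pi$.
Thus complex conjugation commutes with every embedding of the field of
rationality, which proves (i). The space in (ii) is the common kernel of the
projections onto the $L^2_{L,\lambda}$ with $\lambda\notin\Lambda$. By
theorem~\ref{main}(c), it is cut out by linear equations with rational
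coefficients.
\end{proof}

\section{Constant terms and the $L^2$ criterion}\label{sec:criterion}

Our reference for Eisenstein series is \cite{MW}, which includes the function
field case. Let $\cZ_M$ be the group of quasicharacters of $M(\A)/M(\A)^1$. It
is the complex torus $Z(\widehat M)^\circ$. Its algebraic characters are
\[
  z\ \mapsto\ z^y:=z(y(a)),\qquad y\in X_*(T),
\]
and $z^y$ depends only on the projection of $y$ to $\fa_M$. Define
$\re z\in\fa_M^*$ by $|z^y|=q^{-\langle\re z,y\rangle}$. Restriction from
$\cZ_M$ to characters of $\Xi_M$ is surjective with finite kernel, so the latter
also have real parts. A character is called {\em Weil} if all its values are
Weil numbers. Given a parabolic subgroup $P=MU$, we extend $z$ and the modulus
character $\delta_P$ to $G(\A)$ by the Iwasawa decomposition. We write $\fa_M^G$
for the natural complement of $\fa_G$ in $\fa_M$.

Let $f$ be an automorphic form on $\cX$, with constant term $f_P$. The
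translates of $\delta_P^{-1/2}f_P$ under $\Xi_M$ span a finite-dimensional
space. The generalized eigencharacters on this space are the {\em exponents} of
$f$ along $P$. Langlands' criterion \cite[\S5]{Langlands},
\cite[I.4.11]{MW} says that $f$ is square-integrable if and only if
\begin{equation}\label{criterion}
  \langle\re\chi,y\rangle\ <\ 0
\end{equation}
for every $P$, every exponent $\chi$ along $P$, and every nonzero $y$ in the
closed chamber of $P$ in $\fa_M^G$. It is usually stated for cuspidal exponents
only. The two forms agree, because every exponent is the restriction of a
cuspidal exponent along a smaller parabolic subgroup.

Let $\sigma$ be a cuspidal representation of $M(\A)/\Xi_M$. Let $V_P(\sigma)$ be
the finite-dimensional space of functions $\varphi$ on
$U(\A)M(F)\bs G(\A)/K$ such that $m\mapsto\varphi(mk)$ is a $\sigma$-isotypic
cusp form for each $k\in\bK$. The Eisenstein series
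\begin{equation}\label{eis}
  E_P(\varphi,z)(g)\ =\ \sum_{\gamma\,\in\,P(F)\bs G(F)}
  (\varphi\,z\,\delta_P^{1/2})(\gamma g)
\end{equation}
continues to a rational function of $z\in\cZ_M$. So does the standard
intertwining operator $J_{P'|P}(z):V_P(\sigma)\to V_{P'}(\sigma)$, for $P'$
another parabolic subgroup with Levi factor $M$ \cite[IV.1.12]{MW}. These
satisfy $E_P(\varphi,z)=E_{P'}(J_{P'|P}(z)\varphi,z)$. We shall twice use that
an Eisenstein series is regular wherever the cuspidal components of all its
constant terms are \cite[I.4.10]{MW}.

For a Laurent polynomial $\phi:\cZ_M\to V_P(\sigma)$, put
\[
  \theta_\phi\ =\ \int_{\re z\,=\,\mu}E_P(\phi(z),z)\,dz ,\qquad
  \ell_P(\phi)\ =\ \int_{G(F)\bs G(\A)}f\,\theta_\phi\,,
\]
where $\mu$ lies deep in the chamber of $P$. The function $\theta_\phi$ is
compactly supported. Unfolding expresses $\ell_P$ as a pairing with $f_P$, which
is $\Xi_M$-finite. Hence $\ell_P$ is a finite sum $\sum_z\ell_{P,z}$, where
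$\ell_{P,z}(\phi)$ depends only on a finite jet of $\phi$ at $z$. If
$\ell_{P,z}\ne0$, then $z$ is trivial on $\Xi_G$, and $z^{-1}|_{\Xi_M}$ is an
exponent of $f$ along $P$. Every cuspidal exponent arises in this way, for some
$\sigma$.

\begin{lem}\label{cross}
Suppose that the chambers of $P$ and $P'$ are adjacent, and that $J_{P'|P}$ is
regular at $z_0$. If $\ell_{P,z_0}\ne0$, then $\ell_{P',z_0}\ne0$.
\end{lem}

\begin{proof}
Choose $\phi$ with $\ell_{P,z_0}(\phi)\neq0$. Choose also a Laurent polynomial
$d$ on $\cZ_M$ such that $d(z_0)\ne0$ and $d\,J_{P'|P}$ is a Laurent polynomial.
By interpolation there is a Laurent polynomial $b$ such that $bd-1$ vanishes to
high order at $z_0$, while $b$ vanishes to high order at the other points in the
supports of $\ell_P$ and $\ell_{P'}$. Replace $\phi$ by $bd\phi$. Then
$\phi'=J_{P'|P}\phi$ is a Laurent polynomial, and
\[
  \ell_P(\phi)=\ell_{P,z_0}(\phi)\ne0,\qquad
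  \ell_{P'}(\phi')=\ell_{P',z_0}(\phi').
\]
It remains to show that $\theta_\phi=\theta_{\phi'}$.

Let $Q$ be the parabolic subgroup generated by $P$ and $P'$. Summing in stages,
it suffices to prove the equality with the sums in (\ref{eis}) restricted to
$Q(F)$. The resulting Eisenstein series have relative rank one, and satisfy
$E_P^Q(\phi(z),z)=E_{P'}^Q(\phi'(z),z)$. The cuspidal components of their
constant terms are sums of Weyl translates of $\phi$ and $\phi'$. They are
therefore regular on all of $\cZ_M$, and the contour can be moved from one
chamber to the other.
\end{proof}

Call a root hyperplane in $\fa_M$ {\em singular at $z_0$} if $J_{P'|P}$ has a
pole at $z_0$ for some adjacent pair $P,P'$ that it separates. The next statement
is implicit in Langlands' construction of the residual spectrum, and has a local
counterpart in Silberger's work on discrete series \cite{Silberger}. It follows
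directly from (\ref{criterion}) by moving along a line.

\begin{prop}\label{span}
If $f$ is square-integrable and $\ell_{P,z_0}\ne0$, then the hyperplanes
singular at $z_0$ have no common nonzero vector in $\fa_M^G$.
\end{prop}

\begin{proof}
Suppose $y\ne0$ is such a vector. Changing its sign if necessary, we may assume
$\langle\re z_0,y\rangle\le0$. For generic $x$ in the chamber of $P$, the ray
$x+ty$, $t\ge0$, crosses root hyperplanes one at a time. It crosses none of the
singular ones, since it is parallel to them. It eventually stays in the chamber
of some $P''$ whose closure contains $y$. Lemma~\ref{cross} gives
$\ell_{P'',z_0}\ne0$, so $z_0^{-1}$ defines an exponent along $P''$. This
contradicts (\ref{criterion}).
\end{proof}

\section{Poles of the intertwining operators}\label{sec:poles}

Fix a prime $\ell\nmid q$ and an isomorphism $\overline\Q_\ell\cong\C$. Let
$\sigma$ be a cuspidal representation of $M(\A)/\Xi_M$. We use three results on
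Galois representations.

\begin{enumerate}
\item[(G1)] There is a semisimple $\ell$-adic parameter
$\Phi:\operatorname{Gal}(\overline F/F)\to\widehat M$, unramified wherever
$\sigma$ is, whose Frobenius classes are the Satake parameters of $\sigma$
\cite{VL}. At every place $v$, the semisimplification of its restriction to the
Weil group is the Genestier--Lafforgue parameter of $\sigma_v$. These local
parameters are compatible with parabolic induction and with central characters
\cite{GL}.
\item[(G2)] An irreducible lisse sheaf on a smooth curve over $\mathbb F_q$ has
the form $\mathcal F_0\otimes b^{\deg}$, where the Frobenius eigenvalues of
$\mathcal F_0$ are Weil numbers of absolute value one
\cite[Th\'eor\`eme VII.6]{LL}.
\item[(G3)] Let $\mathcal F$ be lisse and pure of integer weight. The Frobenius
eigenvalues on its compactly supported cohomology are Weil numbers with absolute
values in $q^{\Z/2}$. At a place $v$ of ramification, the eigenvalues of a lift
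of Frobenius are Weil numbers with absolute values in $q_v^{\Z/2}$
\cite[3.3.4 and 1.8.4]{Deligne}.
\end{enumerate}

\noindent The use of (G2) to pass from one place to all places, in the next
proof, follows Sawin--Templier \cite{ST} and Ciubotaru--Harris \cite{CH}.

\begin{lem}\label{pure}
For each algebraic representation $r$ of $\widehat M$, the sheaf $r\circ\Phi$ is
a direct sum of pure sheaves of integer weights. The representation $\sigma$ has
a weight $\lambda_\sigma$, and $2\lambda_\sigma\in X^*(T)$.
\end{lem}

\begin{proof}
The cusp forms of a fixed level form a finite-dimensional space defined over
$\Q$ \cite{Harder}. So the Satake parameters $c_v\in\widehat T$ are algebraic.
Their images in $\widehat M/\widehat M_{\mathrm{der}}$ have finite order,
because $\sigma$ is trivial on $\Xi_M$.

Take a form in $\sigma$ that does not vanish at the identity. Its restriction to
$M_{\mathrm{der}}(\A)$ is a nonzero cusp form. For almost all $v$ it is a Hecke
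eigenform, whose parameter is the image of $c_v$ in
$\widehat M/Z(\widehat M)^\circ$. Apply theorem~\ref{cusp}, lift the triple to
$\widehat M$, and fix one place $v$ at which its conclusion holds. Define
$x_\tau\in\fa_T^*$ by $|y(\tau c_v)|=q_v^{-\langle x_\tau,y\rangle}$. Then every
$2x_\tau$ is Weyl-conjugate to $h$. In particular the $x_\tau$ all have the same
length, and $2x_1$ is a cocharacter of $\widehat T$.

It follows that $c_v\overline{c_v}=(2x_1)(q_v^{-1})$ is a rational point of
$\widehat T$. Applying $\tau$ gives
\[
  x_\tau+x_{\tau'}\ =\ 2x_1,\qquad\text{where }\ \tau'(c)=\tau(\overline c).
\]
Strict convexity of the Euclidean norm now forces $x_\tau=x_1$. Thus every
eigenvalue of $r(c_v)$ is a Weil number with absolute value in $q_v^{\Z/2}$.

Write an irreducible constituent of $r\circ\Phi$ as in (G2). Its eigenvalues at
$v$ show that $b$ is a Weil number with $|b|\in q^{\Z/2}$. This proves the first
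assertion. It also shows that, for every $r$, the multiset of normalized weights
of $r(c_{v'})$ is the same at all unramified places $v'$. These multisets
determine the Weyl orbit of $x_1$, so (\ref{weight}) holds with
$\lambda_\sigma=x_1$.
\end{proof}

\begin{lem}\label{local}
Let $v$ be any place. Suppose $\sigma_v$ embeds in a representation induced from
a supercuspidal representation $\rho$ of $M_1(F_v)$, where $M_1\subset M$. Let
$\omega_\rho$ be the central character of $\rho$, and $\varpi_v$ a uniformizer.
Then for each $y\in X_*(A_{M_1})$, the number $\omega_\rho(y(\varpi_v))$ is a
Weil number with absolute value in $q_v^{\Z/2}$.
\end{lem}

\begin{proof}
View $y$ as a character of $\widehat M_1$. By (G1), the number in question is
the value of $y$ on the image of a lift of Frobenius, or its inverse, under the
parameter of $\rho$. It is therefore an eigenvalue of that element on
$r\circ\Phi$, where $r$ has extreme weight $y$. Now apply lemma~\ref{pure} and
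(G3).
\end{proof}

For each pair of Levi subgroups $M_1\subset M_2$ with $M_1$ maximal in $M_2$,
the lattice $X_*(A_{M_1})\cap\fa_{M_1}^{M_2}$ has rank one. Let $Y$ be the
finite set consisting of the generators of these lattices and of all coroots. It
depends only on the root datum.

\begin{prop}\label{poles}
Let $P$ and $P'$ be adjacent. The poles of $J_{P'|P}$ on $V_P(\sigma)$ lie on
finitely many hypersurfaces
\[
  z^y\ =\ \gamma .
\]
Here $\gamma$ is a Weil number with $|\gamma|\in q^{\Z/2}$, and $y\in Y$
projects to a nonzero vector of $\fa_M$ normal to the wall between $P$ and $P'$.
\end{prop}

\begin{proof}
Let $S$ be a finite set of places outside which $K_v=G(\mathcal O_v)$. The
Gindikin--Karpelevich formula \cite{EP} factors the operator as
\begin{equation}\label{factor}
  J_{P'|P}(z)\ =\ \prod_i\frac{L^S(\mathcal F_i,z^{y_i})}
  {L^S(\mathcal F_i,q^{-1}z^{y_i})}\ \cdot\ \bigotimes_{v\in S}J_v(z).
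\end{equation}
The $\mathcal F_i$ are obtained by composing $\Phi$ with algebraic
representations of $\widehat M$. The $y_i$ are coroots whose projections are
normal to the wall, and $L^S(\mathcal F,t)$ is the partial $L$-function in the
variable $t$. By Grothendieck's trace formula, lemma~\ref{pure}, and (G3), the
zeros and poles of these $L$-functions have the asserted form.

It remains to treat a local operator $J_v$. Embed $\sigma_v$ as in
lemma~\ref{local}. Then $J_v(z)$ is the restriction of an intertwining operator
on the representation induced from $\rho\otimes z$. That operator is a product
of rank one operators, attached to Levi subgroups $M_2\supset M_1$. Each such
$M_2$ is generated by $M_1$ and root subgroups for roots that separate $P$ from
$P'$, together with their negatives. The generator $y\in Y$ for
$M_1\subset M_2$ therefore projects to a nonzero normal vector of the wall.

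A rank one operator on a supercuspidal representation is regular unless the
Weyl group of $M_2$ relative to $M_1$ has a nontrivial element fixing that
representation \cite[IV.1]{Waldspurger}. Such an element sends $y$ to $-y$.
Comparing central characters, we see that a pole forces
\[
  \big(\omega_\rho(y(\varpi_v))\,(z^y)^{\deg v}\big)^2\ =\ 1 .
\]
By lemma~\ref{local}, this leaves finitely many values of $z^y$, all of the
asserted form.
\end{proof}

We have not claimed that the poles of the $J_v$, or those due to zeros of
$L$-functions, cancel in (\ref{factor}). It suffices to know where they can lie.

\section{The discrete spectrum}\label{sec:discrete}

\begin{prop}\label{exponents}
There is an integer $N$, depending only on the root datum of $G$, with the
following property. If $f\in L^2_\disc(\cX)$ and $\ell_{P,z}\ne0$, then $z$ is
Weil and $N\re z\in X^*(T)$. In particular, all exponents of $f$ are Weil.
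\end{prop}

\begin{proof}
By proposition~\ref{span}, the normals to the hyperplanes singular at $z$ span
$\fa_M^G$. By proposition~\ref{poles}, there are thus $y_1,\dots,y_r\in Y$ whose
projections form a basis of $\fa_M^G$, and such that each $z^{y_i}$ is a Weil
number with absolute value in $q^{\Z/2}$. Moreover $z$ is trivial on $\Xi_G$.

The $y_i$ and $X_*(A_G)$ generate a subgroup of finite index in the character
lattice of $\cZ_M$. Only finitely many subgroups can arise in this way. The
first assertion follows, since roots of Weil numbers are Weil numbers. The last
one follows because every exponent is the restriction of a cuspidal exponent.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}(a)]
Let $\Pi$ be an irreducible subrepresentation. Choose $K$ with $\Pi^K\ne0$, and
with $K_v=G(\mathcal O_v)$ at every place where $\Pi$ is unramified. Let
$0\ne f\in\Pi^K$. Some cuspidal component of some constant term of $f$ is
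nonzero \cite[I.3.7]{MW}, so $\ell_{P,z}\ne0$ for some $P$, $\sigma$, and $z$.

The Hecke operators act on sections $\phi$ through the Satake transform. Hence,
at each unramified place, the Satake parameter of $\Pi$ is the inverse of that
of $\sigma\otimes z$. By lemma~\ref{pure} and proposition~\ref{exponents}, $\Pi$
has weight $-\lambda_\sigma-\re z$, which lies in $\frac1{2N}X^*(T)$.

Finally, the local components of $\Pi$ are unitary, so their spherical functions
are bounded. This confines the weight to the convex hull of the Weyl orbit of
half the sum of the positive roots \cite{Macdonald}. That compact set contains
finitely many points of $\frac1{2N}X^*(T)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}(b)]
The function $\tau f$ is automorphic, since $\tau$ preserves admissibility.
Constant terms are finite averages, so $(\tau f)_P=\tau(f_P)$. The character
\begin{equation}\label{epsilon}
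  \varepsilon_P\ =\ \tau(\delta_P^{1/2})\big/\delta_P^{1/2}\ \in\ \cZ_M
\end{equation}
has order at most two. The exponents of $\tau f$ along $P$ are the characters
$\varepsilon_P\cdot\tau\chi$, where $\chi$ runs over those of $f$. By
proposition~\ref{exponents}, $\varepsilon_P\cdot\tau\chi$ has the same real part
as $\chi$. So (\ref{criterion}) holds for $\tau f$, and
$\tau f\in L^2_\disc(\cX)$.

The residual spectrum is cut out of $L^2_\disc(\cX)$ by orthogonality to the
cusp forms. These have a basis of finitely supported $\Q$-valued functions, so
the residual spectrum is also stable under $\Aut(\C)$.

Any finite-dimensional $\Aut(\C)$-stable space of functions on $\cX$ has a
$\Q$-valued basis. Indeed, choose points at which evaluation gives coordinates
on the space. The basis dual to these coordinates is fixed by $\Aut(\C)$, whose
fixed field is $\Q$.
\end{proof}

The Satake parameters of $\tau\Pi$ differ from the $\tau(c_v)$ only by elements
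of order at most two. Hence $\tau\Pi$ has the same weight as $\Pi$, and each
$L^2_{G,\lambda}$ also has a $\Q$-valued basis.

\section{The continuous spectrum}\label{sec:continuous}

The remaining assertions involve infinite sums and integrals, which do not in
general commute with $\tau$. We first describe a class of integrals that do. A
{\em Weil binomial} on a complex torus is a function $1-\gamma z^y$, where
$\gamma$ is a Weil number and $y$ is a nontrivial character. For a rational
function $R$, let $R^\tau$ be the result of applying $\tau$ to its coefficients.

\begin{lem}\label{integral}
Let $R$ be a Laurent polynomial divided by a product of Weil binomials, and
suppose $R$ is regular on the maximal compact subgroup of the torus. Let $C$ be
a closed subgroup of that compact group, with Haar probability measure. Then
\[
  \tau\int_CR\ =\ \int_CR^\tau\qquad\text{for all }\tau\in\Aut(\C).
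\]
\end{lem}

\begin{proof}
The irreducible factors of a Weil binomial are again Weil binomials. Write $R$
in lowest terms. No factor with $|\gamma|=1$ can remain in the denominator,
since it would vanish somewhere on the compact torus. After rewriting the
factors with $|\gamma|>1$, we are reduced by linearity to
\[
  R\ =\ \frac{z^{y_0}}{\prod_{i=1}^k(1-\gamma_iz^{y_i})}\,,\qquad|\gamma_i|<1 .
\]
Let $C^\perp$ be the group of characters trivial on $C$. Expanding in geometric
series gives
\[
  \int_CR\ =\ \sum_{n\in\mathcal N}\gamma_1^{n_1}\cdots\gamma_k^{n_k},\qquad
  \mathcal N=\Big\{n\in\Z_{\ge0}^k\ \Big|\ y_0+\sum n_iy_i\in C^\perp\Big\}.
\]
Let $\mathcal N_0$ be the monoid defined by the same condition without $y_0$. By
the lemmas of Gordan and Dickson, $\mathcal N_0$ is finitely generated, and
$\mathcal N$ is a finite union of its translates. The Hilbert--Serre theorem
then gives
\[
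  \sum_{n\in\mathcal N}t^n\ =\ \frac{p(t)}{\prod_j(1-t^{m_j})}
\]
on the open unit polydisc, where $p$ has integer coefficients and the $m_j$ are
nonzero elements of $\mathcal N_0$. The $\gamma_i$ are Weil numbers, so
$(\tau\gamma_1,\dots,\tau\gamma_k)$ also lies in the polydisc. The same formula
therefore computes $\int_CR^\tau$.
\end{proof}

Let $Q=LU$ be a proper parabolic subgroup. Define $V_{Q,\lambda}$ in the same
way as $V_P(\sigma)$, but using all square-integrable automorphic forms on
$L(\A)/\Xi_L$ with weight in the $W$-orbit $\lambda$. It is a finite direct sum
of subspaces of discrete spectra of $L$, at various levels. By
section~\ref{sec:discrete} it has a $\Q$-valued basis. For
$\varphi\in V_{Q,\lambda}$ the series (\ref{eis}) converges in a cone, and
continues to a rational function on $\cZ_L$ which is regular on the maximal
compact subgroup \cite[VI.2.1]{MW}, \cite{BL}.

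\begin{lem}\label{denominator}
Let $\varphi\in V_{Q,\lambda}$ be $\Q$-valued, and let $x\in G(\A)$. Then
$E_Q(\varphi,z)(x)$ is a Laurent polynomial in $z$ divided by a product of Weil
binomials. It equals $R_x(z\delta_Q^{1/2})$ for a rational function $R_x$
defined over $\Q$.
\end{lem}

\begin{proof}
Each cuspidal component of a constant term of $\varphi$, along a parabolic
subgroup $P\subset Q$ with Levi factor $M$, is a finite sum of derivatives at
points $\zeta=z_0$ of families $\varphi_0\,\zeta$. Here
$\varphi_0\in V_P(\sigma)$ for some $\sigma$, and $\zeta\in\cZ_M$. By
proposition~\ref{exponents} for $L$, the points $z_0$ are Weil.

By the constant term formula \cite[II.1.7]{MW}, the cuspidal components of the
constant terms of $E_Q(\varphi,z)$ are sums of Weyl translates of the
corresponding derivatives of $J_{P'|P}(\zeta z)\varphi_0$, where
$P'\cap L=P\cap L$. Factor $J_{P'|P}$ into adjacent operators. The walls that
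are crossed belong to roots outside $L$, so their normals project nontrivially
to $\fa_L$. Proposition~\ref{poles} therefore shows that a product of Weil
binomials in $z$ clears the denominators of all these cuspidal components. The
same product then clears the denominator of $E_Q(\varphi,z)$.

For the second assertion, note that only finitely many
$\gamma\in Q(F)\bs G(F)$ give any one character $\zeta\mapsto\zeta(\gamma x)$ of
$\cZ_L$ \cite{Harder}. Thus (\ref{eis}) is a Laurent series $\Sigma$ in
$\zeta=z\delta_Q^{1/2}$ with rational coefficients. An identity $d\,\Sigma=p$,
with Laurent polynomials $d\neq0$ and $p$, implies $d^\tau\Sigma=p^\tau$. Hence
$p/d$ is fixed by $\Aut(\C)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{main}(c)]
We induct on the semisimple rank. When $G$ is a torus, $\cX$ is finite and there
is nothing to prove.

Let $Q=LU$ be proper, and choose Haar measures giving rational volumes to
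compact open subgroups. By induction, the inner product on $V_{Q,\lambda}$ is
rational on $\Q$-valued functions. We may therefore choose an orthogonal basis
of $\Q$-valued functions $\varphi_i$, whose squared norms $n_i$ are rational.
Let $C$ be the group of unitary elements of $\cZ_L$ that are trivial on $\Xi_G$,
and set
\begin{equation}\label{kernel}
  I_{L,\lambda}(x,x')\ =\ \sum_i\frac1{n_i}\int_C
  E_Q(\varphi_i,z)(x)\,E_Q(\varphi_i,z^{-1})(x')\,dz .
\end{equation}
On $C$ the second Eisenstein series is the complex conjugate of
$E_Q(\varphi_i,z)(x')$. Langlands' spectral theorem \cite[VI.2.1]{MW} says that
$\kappa_{L,\lambda}I_{L,\lambda}$ is the kernel of the orthogonal projection
onto $L^2_{L,\lambda}$, for some constant $\kappa_{L,\lambda}>0$. By part (a),
these spaces and $L^2_\disc(\cX)$ exhaust $L^2(\cX)$.

By lemma~\ref{denominator}, each integrand in (\ref{kernel}) has the form
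\[
  R(z)\ =\ R_x(z\delta_Q^{1/2})\,R_{x'}(z^{-1}\delta_Q^{1/2})
\]
and satisfies the hypotheses of lemma~\ref{integral}. Since $R_x$ and $R_{x'}$
are defined over $\Q$, we have $R^\tau(z)=R(\varepsilon_Qz)$, with
$\varepsilon_Q$ as in (\ref{epsilon}). This character lies in $C$, because
$\delta_Q$ is trivial on the center. Lemma~\ref{integral} and translation
invariance now show that every $\tau$ fixes $I_{L,\lambda}(x,x')$. Hence
$I_{L,\lambda}$ is $\Q$-valued.

Let $f_1,\dots,f_m$ be a $\Q$-valued basis of $L^2_\disc(\cX)$, and let
$(g^{ij})$ be the inverse of its Gram matrix. The kernel of the identity
operator is
\[
  \sum_{L\ne G,\ \lambda}\kappa_{L,\lambda}\,I_{L,\lambda}(x,x')\ +\
  \sum_{i,j}g^{ij}f_i(x)f_j(x') .
\]
It is $\Q$-valued, since points of $\cX$ have rational measure. Applying $\tau$
and subtracting gives
\[
  \sum_{L\ne G,\ \lambda}(\tau\kappa_{L,\lambda}-\kappa_{L,\lambda})\,
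  I_{L,\lambda}(x,x')\ +\ \sum_{i,j}(\tau g^{ij}-g^{ij})\,f_i(x)f_j(x')\ =\ 0 .
\]
The terms of the first sum, and the second sum as a whole, are kernels of
operators with mutually orthogonal ranges. So each of them vanishes.

Consequently every $\kappa_{L,\lambda}I_{L,\lambda}$ is $\Q$-valued, and the
Gram matrix of the $f_i$ is rational. Finally, each $L^2_{G,\lambda}$ has a
$\Q$-valued basis, whose Gram matrix is then rational. The projection onto it
therefore has a $\Q$-valued kernel as well.
\end{proof}

\end{document}
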